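\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{cor}[pro]{Corollary}
\newtheorem{lem}[pro]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[pro]{Remark}
\newtheorem{dfn}[pro]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ov}{\overline}

\title{Optimal triangulations of real algebraic arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how many simplices are needed to triangulate $n$ real algebraic hypersurfaces of bounded degree in dimension $d$, without any assumption on their singularities or their mutual position. In the worst case this number is of order $n^{\kappa(d+1)-1}$, where $\kappa(c)$ is the largest product of positive integers with sum $c$. The exponent grows like $3^{d/3}$, whereas cylindrical decomposition gives $2^d-1$. The upper bound comes from a general theorem which turns suitable covers of the strata of a Whitney stratification into a triangulation of linear size.
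\end{abstract}

\maketitle

\section{Introduction}

An {\bf arrangement} is a finite family of algebraic hypersurfaces of the real projective space $\RP^d$. A {\bf triangulation} of the arrangement is a semialgebraic homeomorphism from a finite simplicial complex onto $\RP^d$ under which every hypersurface corresponds to a subcomplex. Its {\bf size} is the number of simplices.

Let $\kappa(c)$ be the largest product of positive integers whose sum is $c$, with $\kappa(0)=1$. Our main result is the following.

\begin{thm}\label{thm_main}
Given $d$ and $D$, there is a constant $C$ such that every arrangement of $n\geq 1$ hypersurfaces of degree at most $D$ in $\RP^d$ has a triangulation of size at most
$$C\,n^{\kappa(d+1)-1}.$$
\end{thm}

The hypersurfaces may be singular and may meet in any way. The first values of the exponent are displayed below, next to those of the classical bound.

\begin{center}
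\begin{tabular}{|l|c|c|c|c|c|c|c|c|}
\hline
$d$ & 1&2&3&4&5&6&7&8\\ \hline
$\kappa(d+1)-1$ &1&2&3&5&8&11&17&26\\ \hline
$2^d-1$ &1&3&7&15&31&63&127&255\\ \hline
\end{tabular}
\end{center}
\medskip

Theorem \ref{thm_main} is sharp in every dimension, even if one triangulates only the union of the hypersurfaces and allows arbitrary homeomorphisms.

\begin{thm}\label{thm_lower}
For every $d\geq 1$ there is $c>0$ such that, for every $n\geq 1$, some union of at most $n$ hypersurfaces of degree at most $d$ in $\RP^d$ is not homeomorphic to any simplicial complex with fewer than $c\,n^{\kappa(d+1)-1}$ simplices.
\end{thm}

The known bounds for triangulations come from the cylindrical decomposition of G. Collins \cite{co}, which yields a cell complex after a generic linear change of coordinates \cite{ss,bpr}. Each projection squares the number of polynomials, and one ends up with $O(n^{2^d-1})$ cells (see for instance \cite{ed}). A doubly exponential growth is unavoidable for cylindrical decompositions \cite{dh}, but a triangulation is not required to be compatible with any projection.

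Much smaller partitions exist if the cells need not form a complex. The vertical decomposition of Chazelle, Edelsbrunner, Guibas and Sharir \cite{cegs} has $O(n^{2d-4+\ep})$ cells for $d\geq 4$, by work of Koltun \cite{ko}; we refer to \cite{aes} for a recent account. The sum of the Betti numbers of all the sign conditions is only $O(n^d)$ \cite{bpr}. It has therefore long been asked what the true size of triangulations is, and in particular whether it is singly exponential in $d$. This question is discussed by Basu and Karisani \cite{bk}, who construct complexes of singly exponential size having the correct homotopy type up to a fixed dimension.

The two theorems above settle the dependence on the number of hypersurfaces, up to a constant factor. They may be restated for semialgebraic sets.

\begin{cor}\label{cor_sets}
Every compact subset of $\R^d$ defined by a Boolean combination of sign conditions on $n$ polynomials of degree at most $D$ has a semialgebraic triangulation with at most $C(d,D)\,n^{\kappa(d+1)-1}$ simplices.
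\end{cor}

Indeed, once the hyperplane at infinity is added to the arrangement, every polynomial has constant sign on every open simplex of $\R^d$. We make no claim on the dependence of $C$ on $D$, on the complexity of the individual simplices, or on algorithms.

Let us explain the difficulty in Theorem \ref{thm_main}. To subdivide a stratum one needs auxiliary hypersurfaces. These leave traces on the adjacent strata, which must then be subdivided in turn, and the traces multiply from one dimension to the next. Thus a small stratification does not by itself provide a small triangulation. We avoid the traces by covering each stratum independently of the others with simple sets, called tiles. The local conic structure then allows us to assemble a triangulation whose size is linear in the number of incidences between tiles (Theorem \ref{thm_tiles}). These incidences are counted by intersection theory.

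Several ingredients are borrowed. The tiles are built from the logarithmic Gauss map, whose image is Kapranov's visible contour \cite{ka}. The decomposition of a stratified set into conical blocks goes back to Stone \cite{st} (see also \cite{go}). We also rely on the semialgebraic Hauptvermutung of Shiota and Yokoi \cite{sy}, and on the uniqueness of links, for which see \cite{ck}.

\subsection*{Content of the paper.}
In section \ref{sect_strata} we stratify the arrangement. The tiles are constructed and their incidences counted in section \ref{sect_tiles}. Section \ref{sect_links} gathers the facts on links that are used in section \ref{sect_proof}, where Theorem \ref{thm_main} is proved. The example which yields Theorem \ref{thm_lower} is given in section \ref{sect_example}.

\subsection*{Notations and conventions.}
We fix an arrangement as in Theorem \ref{thm_main} and write $X=\RP^d$, regarded as a compact algebraic submanifold of a Euclidean space. A quantity is {\bf bounded} if it is at most a constant depending only on $d$ and $D$. The letter $C$ denotes such constants, and $a\lesssim b$ means $a\leq Cb$. A set has {\bf bounded complexity} if it is described by a bounded number of polynomials of bounded degree.

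Unless otherwise stated, sets and maps are semialgebraic. A {\bf variety} is an irreducible closed subvariety of the complex projective space $\PP^d$, or of a product of complex projective spaces. We shall often use the inequality
\begin{equation}\label{eq_kappa}
k\,\kappa(c)\leq \kappa(c+k),\qquad k\geq 1,\ c\geq 0.
\end{equation}

\section{A stratification of the arrangement}\label{sect_strata}

We need a Whitney stratification in which the boundary of every stratum is cut out by a controlled family of subvarieties.

\subsection{Walls.}
For each variety $Y\subset\PP^d$ choose closed algebraic sets $Y=Y^0\supset Y^1\supset\cdots$, of strictly decreasing dimensions, such that every $Y^i\setminus Y^{i+1}$ is a manifold over which $Y\setminus Y^1$ is Whitney $(b)$ regular. The usual construction is uniform in semialgebraic families, so that the degrees of the $Y^i$ are bounded in terms of $d$ and $\deg Y$. Let $w(Y)$ be the set of the irreducible components of the $Y^i$, $i\geq 1$. Enlarging these sets, we may assume that $w$ commutes with complex conjugation.

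A wall will be a pair $(Z,G)$ of varieties with $G\subsetneq Z$. We call $Z$ its {\bf base}. When we speak of the dimension or of the points of a wall, we mean those of $G$.

\begin{dfn}\label{dfn_walls}
A {\bf chain} consists of walls $(Z_i,G_i)$ and varieties $Y_i$, $1\leq i\leq l$, such that $Y_1=G_1$ and, for $i\geq 2$:
$$\dim G_i\geq\dim G_1,\qquad Y_{i-1}\not\subset G_i,\qquad Y_i \text{ is a component of } Y_{i-1}\cap G_i.$$
We call $Y_l$ the {\bf end} of the chain. The set of {\bf walls} is the smallest set of pairs containing:
\begin{enumerate}
\item the pairs $(\PP^d,G)$, where $G$ is a complex irreducible component of a hypersurface of the arrangement;
\item for every chain, the pairs $(Y_l,G)$, where either $G\in w(Y_l)$, or $l\geq2$ and $G$ is a component of $Y_l\cap Y'$ for some component $Y'\neq Y_l$ of $Y_{l-1}\cap G_l$.
\end{enumerate}
\end{dfn}

The walls produced by a chain have smaller dimension than all the walls of that chain, and $l\leq d$. By induction on the codimension and B\'ezout's theorem, there are finitely many walls, walls and bases have bounded degree, and each chain produces a bounded number of walls. The set of walls is invariant under conjugation.

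\begin{lem}\label{lem_walls}
The number $\nu_c$ of walls whose base has codimension at most $c$ satisfies $\nu_c\lesssim n^{\kappa(c)}$.
\end{lem}

\begin{proof}
Clearly $\nu_0\lesssim n$. Consider a chain whose end has codimension at most $c$, and let $a+1$ be the codimension of $G_1$. Then $l\leq c-a$, and all the bases $Z_i$ have codimension at most $a$. The walls of a chain determine it up to a bounded number of choices. Hence $\nu_c\lesssim \nu_0+\sum_{a<c}\nu_a^{\,c-a}$, and we conclude by induction and (\ref{eq_kappa}).
\end{proof}

We say that a wall $(Z,G)$ {\bf cuts} a variety $V$ if $V\subset Z$ and $V\not\subset G$. We denote by $\mu(V)$ the number of walls whose base contains $V$. Note that $\mu(V)\geq 1$.

\begin{lem}\label{lem_cut}
Let $V\subset \PP^d$ be a variety and let $x\in V$. Some wall through $x$ cuts $V$ in each of the following cases:
\begin{enumerate}
\item there is a chain with $x\in Y_l$, $V\not\subset Y_l$, and $V\subset G_i$ for all $i$;
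\item some wall through $x$ does not contain $V$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $i$ be the first index with $V\not\subset Y_i$. Then $i\geq2$, and $V$ lies in a component $Y'\neq Y_i$ of $Y_{i-1}\cap G_i$. As $Y'$ is the end of a chain, $(Y',G)$ is a wall for any component $G$ of $Y'\cap Y_i$ through $x$. This wall cuts $V$.

(2) Among the walls through $x$ not containing $V$, take one of maximal dimension, say $(Z,G)$. If $V\subset Z$ we are done. Otherwise this wall is produced by a chain with end $Z$. The walls of this chain pass through $x$ and have larger dimension than $G$. They therefore contain $V$, and (1) applies.
\end{proof}

\subsection{The strata.}
A {\bf flat} is either $\PP^d$ or the end of a chain. For a flat $Y$, let $Y^\circ$ be the complement in $Y$ of all the walls which do not contain $Y$. It is Zariski open and dense in $Y$, and every wall either contains it or misses it.

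\begin{pro}\label{pro_strata}
The sets $Y^\circ$ form a Whitney stratification of $\PP^d$. If a flat $Y'$ meets $Y^\circ$, then $Y\subset Y'$.
\end{pro}

\begin{proof}
Let $x\in Y^\circ\cap Y'$, where $Y'$ is the end of a chain. All the walls through $x$ contain $Y$; this applies to the walls of the chain. No wall through $x$ cuts $Y$, so $Y\subset Y'$ by Lemma \ref{lem_cut} (1). In particular the sets $Y^\circ$ are disjoint.

Let us check that they cover $\PP^d$. If $x$ lies on no wall, then $x\in(\PP^d)^\circ$. Otherwise let $Y\ni x$ be a component of the intersection of all the walls through $x$, and let $Y_1=G_1$ be such a wall of least dimension. As long as $Y_i\supsetneq Y$, some wall through $x$ does not contain $Y_i$, and we use it to choose $Y_{i+1}\supset Y$. We obtain a chain with end $Y$, and $x\in Y^\circ$.

Since the elements of $w(Y)$ are walls, $Y^\circ$ is smooth. If $Y\subsetneq Y'$ are flats, then $Y^\circ$ lies in a single set $Y'^i\setminus Y'^{i+1}$, because the elements of $w(Y')$ are walls. Condition $(b)$ is inherited by submanifolds of the smaller stratum, which completes the proof.
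\end{proof}

From now on, the {\bf strata} are the nonempty sets $Y^\circ\cap X$. If $Y^\circ$ has a real point, it meets its conjugate and is thus equal to it. Hence $Y^\circ\cap X$ is a manifold of real dimension $\dim Y$, and the strata form a Whitney stratification of $X$. Every hypersurface of the arrangement is a union of strata.

We write $X_k$ for the union of the strata of dimension at most $k$. By Proposition \ref{pro_strata} it is closed, and the strata of dimension $k$ are closed in $X_k\setminus X_{k-1}$.

\section{Tiles and flags}\label{sect_tiles}

A stratum may have unbounded complexity. In this section we cover it by sets of bounded complexity, each of which is singled out by a polynomial. These polynomials will reduce the counting of incidences to a computation of degrees.

\subsection{Covering the complement of an arrangement.}
Below, $\|\cdot\|$ is the sup norm. If $R$ is a real form of degree $r$, then $|R(z)|/\|z\|^r$ is a continuous function on real projective space, which we denote by $|R|$.

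\begin{pro}\label{pro_cover}
Let $g_1,\dots,g_m$ be nonzero real forms on $\PP^d$ of the same bounded degree, and let $U\subset X$ be the set where none of them vanishes. There exist:
\begin{itemize}
\item a rational map $\Psi$ from $\PP^d$ to a projective space, regular on $U$ and given by real forms of degree at most $Cm$;
\item a finite cover of $U$ by sets $T$ of bounded complexity, closed in $U$;
\item nonnegative real forms $R_T$ on the target of $\Psi$, all of the same bounded degree,
\end{itemize}
such that for every $T$:
\begin{equation}\label{eq_peak}
\inf_{\Psi(T)}|R_T|\geq \frac1C,\qquad\qquad \sum_{T'}\ \sup_{\Psi(T')}|R_T|\leq C .
\end{equation}
In particular each $T$ meets a bounded number of sets $T'$.
\end{pro}

\begin{proof}
The $g_i$ span a vector space of bounded dimension $N$, on which we fix a determinant. For $B\subset\{1,\dots,m\}$ of cardinality $N$ set
$$z_B=\frac{\det (g_b)_{b\in B}}{\prod_{b\in B}g_b},$$
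and let $\Psi=[z_B]_B$. Clearing denominators gives forms of degree at most $Cm$. For $y\in U$ we normalize the vector $z(y)$ by $\|z(y)\|=1$, and we endow $U$ with the pseudodistance $\operatorname{dist}(y,y')=\min_\pm\|z(y)\pm z(y')\|$.

\medskip
\noindent{\it Local coordinates.} Fix $x\in U$ and choose $B$ with $|z_B(x)|=1$. Write $g_i=\sum_{b\in B}\gamma_{ib}\,g_b$ and set
$$c_{ib}=\gamma_{ib}\,\frac{g_b}{g_i}=\pm\frac{z_{B-b+i}}{z_B}.$$
Here $B-b+i$ is $B$ with $b$ replaced by $i$, and $z_{B-b+i}=0$ if this repeats an index. Every ratio $z_{B'}/z_B$ is, up to sign, an $N\times N$ minor of the matrix $(c_{ib})$. Moreover $\sum_b c_{ib}=1$ and $|c_{ib}(x)|\leq 1$.

For each $i$ choose $a(i)\in B$ maximizing $|c_{ia}(x)|$, so that $|c_{i\,a(i)}(x)|\geq 1/N$. For $a,b\in B$, let $i_{ab}$ maximize $|\gamma_{ib}/\gamma_{ia}|$ among the indices $i$ with $a(i)=a$ (the index $a$ is one of them). Put
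$$t_{ab}=\frac{c_{i_{ab}b}}{c_{i_{ab}a}}=\frac{\gamma_{i_{ab}b}}{\gamma_{i_{ab}a}}\cdot\frac{g_b}{g_a}.$$
This defines a map $t$ to $\R^{N^2}$, with $\|t(x)\|\leq1$. If $a(i)=a$, there are constants $\theta_{ib}\in[-1,1]$ such that
\begin{equation}\label{eq_t}
\frac1{c_{ia}}=\frac{g_i}{\gamma_{ia}g_a}=\sum_b\theta_{ib}\,t_{ab},\qquad\qquad c_{ib}=\theta_{ib}\,t_{ab}\,c_{ia}.
\end{equation}
For $K\geq1$, let $\Omega_x(K)\subset U$ be the set where all the $|c_{ib}|$ and $|t_{ab}|$ are at most $K$. By (\ref{eq_t}) and the expression of $z/z_B$ by minors,
\begin{equation}\label{eq_lip}
\operatorname{dist}(y,y')\leq CK^C\,\|t(y)-t(y')\|\qquad\text{for } y,y'\in\Omega_x(K).
\end{equation}
Consequently, for $0<\delta\leq1$, the set $\Omega_x(K)$ is covered by $(CK/\delta)^C$ sets of diameter less than $\delta$.

\medskip
\noindent{\it A peak monomial.} Let
$$R_x=z_B\prod_{a,b\in B}z_{B-a+i_{ab}},\qquad\qquad q_x=|R_x|\circ\Psi .$$
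The function $q_x\leq1$ is $(N^2+1)$-Lipschitz, and $q_x(x)\geq c_0:=N^{-N^2}$. If $q_x(y)\geq1/K$, each factor of $R_x$ has absolute value at least $1/K$ at $y$. These factors include the denominators of the $c_{ib}$ and of the $t_{ab}$, written as ratios of two coordinates. Therefore
\begin{equation}\label{eq_level}
\{q_x\geq 1/K\}\subset\Omega_x(K).
\end{equation}

\medskip
\noindent{\it The cover.} For $\eta\leq 1/(2N)$ let
$$T_x=\{y\in X:\ g_a(y)\neq0\text{ for } a\in B,\ \ \|t(y)-t(x)\|\leq\eta\}.$$
This set has bounded complexity. The sum in (\ref{eq_t}) has absolute value at least $1$ at $x$, hence at least $1/2$ on $T_x$. Thus $T_x$ is a closed subset of $U$, contained in $\Omega_x(4)$.

We now choose constants depending only on $N$. Take $\delta_2\leq 1$ such that $q_x\geq c_0/2$ on the closed ball of radius $\delta_2$ around $x$. By (\ref{eq_lip}), we can fix $\eta$ so that $T_x$ lies in the ball of radius $\delta_2/2$. Each $t_{ab}$ is a ratio of two coordinates whose denominator has absolute value at least $1/N$ at $x$. So $T_x$ contains the ball of some radius $\delta_1\leq\delta_2/2$.

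Let $\Lambda\subset U$ be a maximal $\delta_1$-separated set. It is finite, and the $T_x$, $x\in\Lambda$, cover $U$. By (\ref{eq_level}), any ball of radius $\delta_2$ is covered by a bounded number of sets of diameter less than $\delta_1$, and hence contains a bounded number of points of $\Lambda$. It follows that a set of diameter less than $\delta_1$ meets a bounded number of the $T_y$, $y\in\Lambda$.

Using (\ref{eq_level}) again, we see that $\{q_x\geq2^{-j}\}$ meets at most $C2^{Cj}$ of the sets $T_y$. Hence (\ref{eq_peak}) holds with $R_{T_x}=R_x^{\,s}$, where $s$ is a sufficiently large bounded even integer.
\end{proof}

Let $S=Y^\circ\cap X$ be a stratum. By Lemma \ref{lem_cut} (2), it is the complement in $Y\cap X$ of the walls which cut $Y$. For each of these walls take a sum of squares, of a fixed bounded degree, having the same real zeros. Add a positive definite form of that degree. We apply Proposition \ref{pro_cover} to these forms, whose number is at most $\mu(Y)+1$, and denote the resulting map by $\Psi_S$.

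\begin{dfn}
The nonempty sets $T\cap Y$ so obtained are the {\bf tiles} of $S$. A {\bf flag} is a sequence of tiles $T_1,\dots,T_s$, lying in strata of strictly increasing dimensions, such that
$$T_1\cap\ov{T_2\cap\ov{\cdots\cap\ov{T_s}}}\neq\emptyset .$$
\end{dfn}

The tiles of $S$ cover $S$, are closed in $S$, have bounded complexity, and satisfy (\ref{eq_peak}).

\subsection{A tree of varieties.}
We define a finite rooted tree. Each node consists of a list of strata and a variety $W$, lying in the product of $\PP^d$ with the targets of the maps $\Psi_S$, for $S$ in the list. We denote by $p$ the projection onto $\PP^d$ and write $\mu(W)$ for $\mu(p(W))$. The root is $\PP^d$, with the empty list. A node $W$ has children of two kinds.
\begin{enumerate}
\item[(i)] For each wall cutting $p(W)$, choose a hypersurface $H$ of bounded degree which contains the wall but not $p(W)$. The distinct components of the sets $W\cap p^{-1}(H)$ are children of $W$, with the same list.
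\item[(ii)] Let $Y^\circ$ contain the generic point of $p(W)$. Suppose that $S=Y^\circ\cap X$ is a stratum which is not in the list, and that $\Psi_S$ is defined at this generic point. Then the closure of the graph of $\Psi_S\circ p$ over $W$ is a child of $W$, and $S$ is appended to its list.
\end{enumerate}
Steps of the first kind lower $\dim W$ by one. Along a branch the flat $Y$ can only decrease, by Proposition \ref{pro_strata}. The height of the tree is thus at most $2d+1$.

Let $h$ be the hyperplane class of $\PP^d$, and $\lambda$ the sum of the hyperplane classes of the other factors. For $0\leq j\leq\dim W$ we set
$$\delta_j(W)=h^j\cdot\lambda^{\dim W-j}\cdot[W],\qquad\qquad \delta(W)=\sum_j\delta_j(W).$$
These numbers are nonnegative, and $\delta_j(W)=0$ if $j>\dim p(W)$.

\begin{lem}\label{lem_tree}
The sum of the $\delta(W)$ over all the nodes is at most $Cn^{\kappa(d+1)-1}$.
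\end{lem}

\begin{proof}
For $0\leq j\leq d$ put
$$\Phi_j(\mu)=\sum_{k=0}^j n^{\kappa(d+1)-\kappa(d+1-j+k)}\mu^k,\qquad\Phi(W)=\sum_j\delta_j(W)\,\Phi_j(\mu(W)).$$
For $\mu\geq1$ we have $\Phi_j(\mu)\geq1$ and $\mu\,\Phi_{j-1}(\mu)\leq\Phi_j(\mu)$. In particular $\delta(W)\leq\Phi(W)$. At the root, $\delta_d=1$, the other $\delta_j$ vanish, and $\mu\lesssim n$. As $\kappa(k+1)\geq k+1$, we get $\Phi(\PP^d)\lesssim n^{\kappa(d+1)-1}$.

Since the height is bounded, it suffices to show that the sum of $\Phi$ over the children of a node $W$ is at most $C\Phi(W)$. Write $\mu=\mu(W)$.

Let $W'$ be a child of the second kind, and $\lambda_S$ the new hyperplane class. The map $\Psi_S$ is given by forms of some degree $a\lesssim\mu(Y)\leq\mu$, so that $ah-\lambda_S$ is effective on $W'$. As $h$, $\lambda$ and $\lambda_S$ are nef, replacing $\lambda_S$ by $ah$ can only increase intersection numbers. Hence $\delta_j(W')\lesssim\sum_{u\geq0}\mu^u\,\delta_{j+u}(W)$. Since $\mu(W')=\mu$, this gives $\Phi(W')\lesssim\Phi(W)$.

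Let now $W'$ range over the children of the first kind. Fix $j\geq1$ and put $c=d+1-j$. At most $\mu$ hypersurfaces are used, so that
$$\sum_{W'}\delta_{j-1}(W')\lesssim\mu\,\delta_j(W).$$
If $\delta_{j-1}(W')\neq0$, every base containing $p(W')$ has codimension at most $c$, whence $\mu\leq\mu(W')\leq\nu_c$. Let $Z$ be a base not containing $p(W)$, and $H$ a hypersurface of bounded degree containing $Z$ but not $p(W)$. The children with $p(W')\subset Z$ are components of $W\cap p^{-1}(H)$, so the sum of their $\delta_{j-1}$ is at most $C\delta_j(W)$. Summing over the walls with base of codimension at most $c$, we obtain
$$\sum_{W'}\delta_{j-1}(W')\,(\mu(W')-\mu)\lesssim\nu_c\,\delta_j(W).$$
Since $\mu(W')^k\leq\mu^k+k\nu_c^{k-1}(\mu(W')-\mu)$, the last two estimates and Lemma \ref{lem_walls} yield
$$\sum_{W'}\delta_{j-1}(W')\,\Phi_{j-1}(\mu(W'))\lesssim\delta_j(W)\Big(\mu\,\Phi_{j-1}(\mu)+\sum_{k=1}^{j-1}n^{\kappa(d+1)-\kappa(c+1+k)+k\kappa(c)}\Big).$$
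By (\ref{eq_kappa}), $\kappa(c+1+k)\geq(k+1)\kappa(c)$. Each term of the last sum is thus at most $n^{\kappa(d+1)-\kappa(c)}$, which is the constant term of $\Phi_j$. The right-hand side is therefore at most $C\delta_j(W)\Phi_j(\mu)$, as required.
\end{proof}

\subsection{The number of flags.}

\begin{pro}\label{pro_flags}
There are at most $Cn^{\kappa(d+1)-1}$ flags.
\end{pro}

\begin{proof}
Let $J=(T_1,\dots,T_s)$ be a flag, with $T_i$ a tile of $S_i$. Put $\Gamma_{s+1}=X$, and let $\Gamma_i$ be the closure of
$$\{(\xi,\Psi_{S_i}(p(\xi))):\ \xi\in\Gamma_{i+1},\ p(\xi)\in T_i\}.$$
By compactness, $p(\Gamma_i)=\ov{T_i\cap p(\Gamma_{i+1})}$. Hence $\Gamma_1$ is nonempty.

We claim that $\Gamma_i$ is covered by the nodes with list $(S_s,\dots,S_i)$. Assume this for $i+1$, and let $\xi\in\Gamma_{i+1}$ lie in a node $W$, with $p(\xi)\in T_i$. Let $Y^\circ$ contain the generic point of $p(W)$. If $p(\xi)\notin Y^\circ$, some wall through $p(\xi)$ misses $Y^\circ$, and so does not contain $p(W)$. By Lemma \ref{lem_cut} (2), $\xi$ then lies in a child of the first kind. Repeating this, we reach a node for which $Y^\circ\cap X=S_i$. Its child of the second kind contains $(\xi,\Psi_{S_i}(p(\xi)))$. As the nodes are closed, the claim follows.

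For each flag $J$ choose a point $\xi^J\in\Gamma_1$ and a node with list $(S_s,\dots,S_1)$ containing it. The component $\xi^J_i$ of this point in the target of $\Psi_{S_i}$ lies in the closure of $\Psi_{S_i}(T_i)$. Fix a node $W$, and consider the square matrix, indexed by the flags assigned to $W$, with entries
$$A_{JJ'}=\prod_{i=1}^s|R_{T_i}|(\xi^{J'}_i),\qquad J=(T_1,\dots,T_s).$$
By (\ref{eq_peak}), its diagonal entries are at least $1/C$ and its row sums are at most $C$. Its eigenvalues thus have modulus at most $C$. Looking at the trace, we see that the number of flags assigned to $W$ is at most $C\operatorname{rank}A$.

After a rescaling of the columns, the rows of $A$ are the values at points of $W$ of forms of one fixed bounded multidegree. Multiply these forms by a linear form on $\PP^d$ vanishing at none of the points $p(\xi^{J'})$. They become linear forms in a Segre--Veronese embedding, in which $W$ has degree at most $C\delta(W)$. The linear forms on a projective variety span a space of dimension at most its degree plus its dimension. Hence $\operatorname{rank}A\lesssim\delta(W)$, and Lemma \ref{lem_tree} completes the proof.
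\end{proof}

\section{Cores, neighborhoods and links}\label{sect_links}

In the next section we shall remove from $X$ a large number of small neighborhoods. The remaining sets will have unbounded complexity. The operations introduced here will allow us to recognize their topology nevertheless.

\subsection{Some classical theorems.}
Besides the triangulation theorem and Hardt's triviality theorem \cite{bcr,bpr}, we use the following results.
\begin{enumerate}
\item[(A)] A continuous function on a compact set becomes piecewise linear in some triangulation, which can be taken compatible with finitely many given subsets (\cite{s1}, \cite[Theorem 2.2]{s2}).
\item[(B)] If two compact polyhedra, each with a finite list of subpolyhedra, are semialgebraically homeomorphic, then they are PL homeomorphic, the subpolyhedra being matched in both cases (\cite{sy}, \cite[Theorem 2.1]{s2}).
\item[(C)] Let $f$ be a proper $C^1$ map from a locally closed Whitney stratified set to an open cube, submersive on every stratum. Then $f$ has a semialgebraic trivialization preserving the strata (\cite{cs}, \cite[Chapter II]{s1}).
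\item[(D)] A regular neighborhood of a collapsible polyhedron in a PL manifold, possibly with boundary, is a ball (Whitehead, see \cite[Chapter II]{hu}).
\end{enumerate}

\begin{lem}\label{lem_unique}
Let $P$ be a compact set with finitely many given subsets, and let $f,g\geq0$ be continuous functions on $P$ with the same zeros. For all small $\ep,\ep'>0$, some homeomorphism of $P$ preserving the subsets maps $\{f<\ep\}$ onto $\{g<\ep'\}$ and $\{f=\ep\}$ onto $\{g=\ep'\}$. In a suitable triangulation, $\{f\leq\ep\}$ is a regular neighborhood of $f^{-1}(0)$.
\end{lem}

\begin{proof}
Apply (A) to $f$ and to $g$, and identify the two polyhedra by (B). We may then assume that $f$ and $g$ are linear on the simplices of one triangulation, compatible with the subsets. Their zero set is a full subcomplex, and the small sublevel sets are derived neighborhoods of it. Two derived neighborhoods are exchanged by a homeomorphism preserving every simplex.
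\end{proof}

A {\bf gauge} on a locally closed set $M$ is a continuous function $\phi>0$ such that $\{\phi\geq\eta\}$ is compact for all $\eta>0$. For $\eta$ small, the pair $(\{\phi\geq\eta\},\{\phi=\eta\})$ is the {\bf core} of $M$. By Lemma \ref{lem_unique}, applied to the one-point compactification of $M$, it is independent of $\phi$ and $\eta$, up to a homeomorphism respecting finitely many given subsets. The core of a closed subset of $M$ is its trace on the core of $M$.

\subsection{Marked sets.}
Let $\T$ be a stratification of $X$ satisfying the frontier condition. Its elements will be called {\bf marks}.

\begin{dfn}
A {\bf marked set} is a locally closed set $M$, partitioned into subsets $M|_\sigma$, $\sigma\in\T$, such that the closure of $M|_\sigma$ in $M$ lies in $M|_{\ov\sigma}$. Here, if $\tau$ is a union of marks, $M|_\tau$ is the union of the $M|_\sigma$ with $\sigma\subset\tau$. We write $M\simeq M'$ if there is a homeomorphism preserving the marks.
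\end{dfn}

The locally closed subsets of $X$ are marked sets in an obvious way, and so is $M\times\R$ for any marked set $M$.

Let $\tau$ be a locally closed union of marks. Choose an open set $O\subset M$ containing $M|_\tau$ as a closed subset, a gauge $\phi$ on $O$, and a continuous function $\rho\geq0$ on $O$ with zero set $M|_\tau$. For $\eta$ small, and then $\ep$ small, we define the marked sets
$$N_\tau M=\{\phi>\eta,\ \rho<\ep\},\qquad\qquad L_\tau M=\{\phi>\eta,\ \rho=\ep\}.$$

\begin{lem}\label{lem_local}
Up to $\simeq$, these sets do not depend on the choices. In particular they do not change if $M$ is replaced by an open subset containing $M|_\tau$.
\end{lem}

\begin{proof}
For fixed $O$, use the uniqueness of the core, and then Lemma \ref{lem_unique} on the core. It remains to compare $O$ with a smaller set $O'$. The function
$$\psi=\min\big(1,\ \operatorname{dist}(\cdot,O\setminus O')/\rho\big)$$
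(for the Euclidean distance) is continuous on $O$, vanishes exactly off $O'$, and equals $1$ near $M|_\tau$. So $\phi\psi$ is a gauge on $O'$, which gives the same sets as $\phi$ when $\ep$ is small.
\end{proof}

\begin{dfn}
A {\bf model of type} $(\tau_1,\dots,\tau_s)$ is a marked set obtained from $X$ by applying, for $i=1,\dots,s$ in this order, one of the operations $N_{\tau_i}$, $L_{\tau_i}$, followed by a product with some $\R^{u}$, $u\geq0$.
\end{dfn}

\begin{lem}\label{lem_incidence}
If a model of type $(\tau_1,\dots,\tau_s)$ is nonempty, there are marks $\sigma_i\subset\tau_i$ with $\sigma_i\subset\ov{\sigma}_{i+1}$ for all $i<s$.
\end{lem}

\begin{proof}
Suppose that a mark $\sigma$ occurs in $N_\tau M$ or $L_\tau M$. Letting $\ep$ tend to zero in the compact core, we find a point of $M|_\tau$ in the closure of $M|_\sigma$. So some mark contained in $\tau\cap\ov\sigma$ occurs in $M$. We conclude by descending induction.
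\end{proof}

\begin{lem}\label{lem_convex}
Let $\tau$ be an open simplex of a triangulation of $X$ whose simplices are unions of marks, and let $\Delta$ be a proper closed face of $\ov\tau$. Let $M$ be a model of type $(\tau_1,\dots,\tau_s)$, and assume that each of the sets $\ov\tau_i$ and $\ov\tau_i\setminus\tau_i$ meets $\ov\tau$ in a closed face. (Empty faces are allowed.) If $M|_\tau\neq\emptyset$, the core $(P,P')$ of $M|_{\ov\tau\setminus\Delta}$ is such that $P$ is a closed ball with interior $(P\setminus P')|_\tau$.
\end{lem}

\begin{proof}
Identify $\ov\tau$ with a linear simplex. Every closed face is the zero set of a nonnegative affine function. We claim that $M|_{\ov\tau}$ is homeomorphic, compatibly with the faces of $\ov\tau$, to a bounded subset of some $\ov\tau\times\R^u$ defined by affine equations and strict affine inequalities.

This holds for $X$, and is stable under products with $\R\cong(0,1)$. The operations $N_{\tau_i}$ and $L_{\tau_i}$ commute with the restriction to $\ov\tau$. To perform them, take for $O$ the complement of the face given by $\ov\tau_i\setminus\tau_i$. The minimum of the affine functions which are required to be positive on $O$ is a gauge, and $\rho$ may be taken affine. The result is of the same form, which proves the claim.

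With a gauge of the same kind, $P$ is a convex polytope. Its subset $(P\setminus P')|_\tau$ is obtained by making all the inequalities strict. Being nonempty, it is the relative interior of $P$.
\end{proof}

\section{Proof of the triangulation theorem}\label{sect_proof}

Theorem \ref{thm_main} follows at once from Proposition \ref{pro_flags} and the next statement, whose proof occupies this section.

\begin{thm}\label{thm_tiles}
Suppose that each stratum of a Whitney stratification of $X$ is covered by finitely many relatively closed tiles of bounded complexity, and that each tile meets a bounded number of tiles. Then $X$ has a triangulation, each open simplex of which lies in a stratum, whose size is at most $C$ times the number of flags.
\end{thm}

We first attach a triangulation $K_I$ of $X$ to every set $I$ of tiles, by induction on $|I|$. Take a triangulation compatible with all the tiles meeting a tile of $I$, and with the simplices of all the $K_J$, $J\subsetneq I$. Let $K_I$ be its barycentric subdivision. The triangulation theorem is uniform \cite[Chapter 5]{bpr}, so we may assume that the number and the complexity of the simplices of $K_I$ are bounded when $|I|$ is bounded.

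We fix a Whitney stratification $\T$ of $X$, satisfying the frontier condition, compatible with the strata and with the simplices of all the $K_I$. Its size will play no role.

\subsection{Handles.}\label{sect_handles}
We shall choose successively $C^3$ functions $\rho_\alpha\geq0$ on $X$ and small numbers $\ep_\alpha>0$, for $\alpha=1,2,\dots$. The indices $\alpha$ are called {\bf handles}. At any moment, $\beta$ ranging over the handles already chosen, we set
$$P=\{\rho_\beta\geq\ep_\beta\text{ for all }\beta\}.$$
For a set $\Sigma$ of such handles, the {\bf face} $F_\Sigma$ is the set of points of $P$ at which $\rho_\beta=\ep_\beta$ holds exactly for $\beta\in\Sigma$.

A semialgebraic function has finitely many critical values. Taking each $\ep_\alpha$ small enough, we may thus assume that, for every $\Sigma$, the point $(\ep_\beta)_{\beta\in\Sigma}$ is a regular value of $(\rho_\beta)_{\beta\in\Sigma}$ on every mark. A nonempty face is then a manifold of dimension $d-|\Sigma|$, transverse to the marks.

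\begin{lem}\label{lem_corners}
\begin{enumerate}
\item Let $Q\subset X$ be defined by some conditions of the form $\rho_\beta=\ep_\beta$, $\rho_\beta>\ep_\beta$ or $\rho_\beta<\ep_\beta$, at most one for each $\beta$. Then $\ov Q$ is obtained by relaxing the strict inequalities, and $(\ov Q,\ov Q\setminus Q)$ is homeomorphic to the core of $Q$, compatibly with the marks.
\item Let $\Sigma\subset\Sigma'$ and $u=|\Sigma'\setminus\Sigma|$. Some open neighborhood of $\ov F_{\Sigma'}$ in $\ov F_\Sigma$ is $\simeq\ov F_{\Sigma'}\times[0,1)^u$, with $\ov F_{\Sigma'}$ corresponding to $\ov F_{\Sigma'}\times\{0\}$ and $F_\Sigma$ to $F_{\Sigma'}\times(0,1)^u$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $t$ range over a small open cube centered at $\ep=(\ep_\beta)$. Stratify the product of $X$ with this cube by the marks and the signs of the $\rho_\beta-t_\beta$. By transversality, this is a Whitney stratification on which the projection to the cube is submersive. By (C), there is a continuous family of homeomorphisms $h_t$ of $X$, preserving the marks, with $h_\ep=\mathrm{id}$, such that $\rho_\beta\circ h_t-t_\beta$ has the sign of $\rho_\beta-\ep_\beta$.

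For (1), the minimum of the $|\rho_\beta-\ep_\beta|$ occurring in strict inequalities is a gauge on $Q$. The corresponding core is the image of the relaxed set under $h_t$, for a suitable $t$ which may be taken arbitrarily close to $\ep$. For (2), use the map $(x,t)\mapsto h_t(x)$, where $t_\beta\geq\ep_\beta$ for $\beta\in\Sigma'\setminus\Sigma$ and $t_\beta=\ep_\beta$ otherwise.
\end{proof}

Each new handle $\alpha$ will come with a set $\Sigma_\alpha$ of earlier handles, a set $I_\alpha$ of tiles, and an open simplex $\tau_\alpha$ of $K_{I_\alpha}$, such that
$$A_\alpha=\ov F_{\Sigma_\alpha}\cap\tau_\alpha$$
is compact. We call $A_\alpha$ the {\bf center} of $\alpha$, and we take for $\rho_\alpha$ any nonnegative $C^3$ function with zero set $A_\alpha$ (such functions exist by \cite{dm}). The next lemma describes how a face is split by the new handle.

\begin{lem}\label{lem_step}
Let $F_\Sigma$ be a face before $\alpha$ is added. Put $\tau=\tau_\alpha$, $\Sigma'=\Sigma\cup\Sigma_\alpha$ and $u=|\Sigma'\setminus\Sigma|$. For $\ep_\alpha$ small enough:
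\begin{align*}
F_\Sigma\cap\{\rho_\alpha>\ep_\alpha\}&\simeq F_\Sigma\setminus A_\alpha,\\
F_\Sigma\cap\{\rho_\alpha<\ep_\alpha\}&\simeq N_\tau F_{\Sigma'}\times\R^u,\\
F_\Sigma\cap\{\rho_\alpha=\ep_\alpha\}&\simeq
\begin{cases}L_\tau F_{\Sigma'}&\text{if }u=0,\\ N_\tau F_{\Sigma'}\times\R^{u-1}&\text{if }u>0.\end{cases}
\end{align*}
\end{lem}

\begin{proof}
The first line follows from Hardt's theorem. For the others, note that $A_\alpha\cap\ov F_\Sigma=\ov F_{\Sigma'}\cap\tau$. By Lemma \ref{lem_unique} on $\ov F_\Sigma$, we may replace $\rho_\alpha$ near its zero set by $\rho_\alpha(x)+t_1+\dots+t_u$, in the coordinates $(x,t)$ of Lemma \ref{lem_corners} (2). For $u>0$, the two sets to be identified become products of $F_{\Sigma'}\cap\{\rho_\alpha<\ep_\alpha\}$ with open simplices, of dimensions $u$ and $u-1$. Finally, $\ov F_{\Sigma'}$ is a core of $F_{\Sigma'}$ by Lemma \ref{lem_corners} (1). So the traces of $\{\rho_\alpha<\ep_\alpha\}$ and $\{\rho_\alpha=\ep_\alpha\}$ on $F_{\Sigma'}$ are $\simeq N_\tau F_{\Sigma'}$ and $\simeq L_\tau F_{\Sigma'}$.
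\end{proof}

The first set of this lemma is the new face $F_\Sigma$, and the third one is the new face $F_{\Sigma\cup\{\alpha\}}$. The second one is removed from $P$. If it is nonempty, we call it a {\bf piece} and denote it by $Q_{\Sigma,\alpha}$.

\subsection{The choice of the centers.}
The handles are chosen in stages $k=0,\dots,d$. At the beginning of stage $k$ we shall have $P\cap X_{k-1}=\emptyset$. We denote by $F^0_\Sigma$ the faces at this moment, and by $Y$ the compact set $P\cap X_k$.

For $x\in Y\cap F^0_\Sigma$, let $I$ consist of the tiles containing $x$ and of the elements of the sets $I_\beta$, $\beta\in\Sigma$. Let $\tau$ be the open simplex of $K_I$ containing $x$. The {\bf cell} of $x$ is
$$e=F^0_\Sigma\cap\tau .$$
The simplex $\tau$ lies in a tile of $I$ containing $x$. By the choice of $K_I$, every tile which meets $\tau$ therefore contains $\tau$. Hence the triple $(\Sigma,I,\tau)$ is the same at all the points of $e$, and the cells partition $Y$.

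Stage $k$ has one handle $\alpha$ for each cell, with $(\Sigma_\alpha,I_\alpha,\tau_\alpha)=(\Sigma,I,\tau)$. The cells are treated in order of nondecreasing dimension. As $|\Sigma|\leq d$, the cardinality of $I_\alpha$ is bounded, by induction on $k$.

That this construction makes sense is shown by the next two lemmas, which are proved together by induction on the stages: Lemma \ref{lem_cells} at stage $k$ uses Lemma \ref{lem_models} for the earlier stages only. Given a set $\Sigma$ of handles, let $\Sigma^*$ be the smallest set which contains $\Sigma$, and contains $\Sigma_\beta$ whenever it contains $\beta$. By a model of type $\Sigma^*$ we mean a model of type $(\tau_\beta)_{\beta\in\Sigma^*}$, the handles being listed in increasing order.

\begin{lem}\label{lem_cells}
The closure of a cell $e$ is a closed ball with interior $e$, and its boundary is a union of cells. When the handle $\alpha$ of $e$ is added, $A_\alpha=e\cap P=\ov e\cap P$, and this set is compact. At the end of stage $k$, we have $P\cap X_k=\emptyset$.
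\end{lem}

\begin{lem}\label{lem_models}
Every nonempty face $F_\Sigma$ is $\simeq$ to an open subset of a model $M_\Sigma$ of type $\Sigma^*$. This subset is obtained by removing the sets $M_\Sigma|_{\tau_\gamma}$, where $\gamma$ ranges over the handles whose center met $F_\Sigma$ when they were added. Every piece $Q_{\Sigma,\alpha}$ is $\simeq$ to a model of type $(\Sigma\cup\{\alpha\})^*$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem_cells}]
Let $(\Sigma,I,\tau)$ be the triple of $e$, and let $T\in I$ be a tile containing $\tau$. For $\beta\in\Sigma^*$ we have $I_\beta\subsetneq I$. Since $K_I$ is a barycentric subdivision, $\ov\tau_\beta$ and $\ov\tau_\beta\setminus\tau_\beta$ meet $\ov\tau$ in closed faces. For the same reason $\Delta=\ov\tau\cap X_{k-1}=\ov\tau\cap(\ov T\setminus T)$ is a closed face.

The simplices $\tau_\gamma$ of the earlier stages lie in $X_{k-1}$, which misses $F^0_\Sigma$. So Lemma \ref{lem_models} gives $F^0_\Sigma\cap\ov\tau\simeq M_\Sigma|_{\ov\tau\setminus\Delta}$. By Lemmas \ref{lem_corners} (1) and \ref{lem_convex}, the set $\ov{F^0_\Sigma}\cap\ov\tau$ is a closed ball with interior $e$. It is therefore equal to $\ov e$.

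Let $(\Sigma',I',\tau')$ be the triple of a point of $\ov e$. Then $\Sigma'\supset\Sigma$, and $I'\supset I$ because the tiles of the $k$-dimensional strata are closed in $X_k\setminus X_{k-1}$. Hence $\tau'\subset\ov\tau$, and the cell of this point lies in $\ov e$.

When $\alpha$ is added, the cells of $\ov e\setminus e$ have already been removed from $P$. Thus $e\cap P\subset A_\alpha\subset\ov e\cap P=e\cap P$. The handle $\alpha$ removes what is left of $e$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_models}]
We start from $M_\emptyset=X$ and add one handle $\alpha$ at a time. If $A_\alpha$ meets $F_\Sigma$, then $\Sigma_\alpha\subset\Sigma$ and $A_\alpha\cap F_\Sigma=F_\Sigma\cap\tau_\alpha$. The first line of Lemma \ref{lem_step} thus settles the case of the faces which already exist.

Consider a nonempty new face, or a piece. With the notations of Lemma \ref{lem_step}, the set $F_{\Sigma'}\cap\tau_\alpha\subset A_\alpha$ is nonempty. We have to show that $F_{\Sigma'}$ may be replaced by $M_{\Sigma'}$ in that lemma. By Lemma \ref{lem_local}, it suffices to check that $\tau_\gamma\cap\tau_\alpha=\emptyset$ for every earlier handle $\gamma$ whose center met $F_{\Sigma'}$.

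If $\gamma$ belongs to an earlier stage, the two simplices lie in different strata. Suppose that $\gamma$ belongs to the current stage. Throughout this stage $F_{\Sigma'}$ lies in a single initial face $F^0_{\Sigma''}$, which meets the cells of both $\gamma$ and $\alpha$. So $\Sigma_\gamma=\Sigma_\alpha$. If $\tau_\gamma$ met $\tau_\alpha$, the same tiles would contain them. We would get $I_\gamma=I_\alpha$, then $\tau_\gamma=\tau_\alpha$, and finally $\gamma=\alpha$.
\end{proof}

\subsection{The conic structure of the pieces.}
Fix a piece $Q=Q_{\Sigma,\alpha}$, where $\alpha$ belongs to stage $k$ and has cell $e$. Let $F$ be the face $F_{\Sigma\cup\Sigma_\alpha}$ just before $\alpha$ is added, and let $\tau=\tau_\alpha$. Then $Q\simeq N_\tau F\times\R^u$. As $F$ meets $e$, the handles of $\Sigma\setminus\Sigma_\alpha$ all belong to stage $k$. Let $\Lambda$ be the set of their cells.

\begin{lem}\label{lem_center}
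The set $A_\alpha\cap\ov F$ is homeomorphic to a cone over a compact polyhedron.
\end{lem}

\begin{proof}
Order the cells of $Y$ by inclusion of their closures. By Lemma \ref{lem_cells} and successive coning, $Y$ is homeomorphic to the order complex of this poset. In barycentric coordinates $(x_a)$, the closure of a cell $a$ is the zero set of
$$\ell_a=\sum_{b\not\leq a}x_b .$$
Apply Lemma \ref{lem_unique} on $Y\cap P$ once for each cell $a$ treated before $e$, keeping track of the cells and of the previous level sets. This replaces the function and the threshold of the handle of $a$ by $\ell_a$ and a small number $\eta_a\in(0,1)$. We may take these numbers strictly decreasing in the order of treatment. Put $\eta_e=0$. Our set is then homeomorphic to the set $R$ defined by
$$\ell_a=\eta_a\ \text{ for } a\in\Lambda\cup\{e\},\qquad\quad\ell_a\geq\eta_a\ \text{ for the other cells treated before } e.$$

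Let $x\in R$ and $a\in\Lambda\cup\{e\}$. We claim that $x_a>0$. As $\ell_a(x)<1$, the support of $x$ has a largest element $b\leq a$. If $b\neq a$, then $\ell_b(x)=\ell_a(x)=\eta_a<\eta_b$, which is excluded. This proves the claim, and shows that $\Lambda\cup\{e\}$ is totally ordered, with largest element $e$.

There is a unique point $v$ with support $\Lambda\cup\{e\}$ satisfying the equations of $R$. For any other cell $a$ treated before $e$, the number $\ell_a(v)$ equals either $1$ or some $\eta_b$ with $b<a$. So $v$ satisfies all the inequalities strictly.

By the claim, every closed simplex meeting $R$ contains $v$. A ray issued from $v$ inside such a simplex, and satisfying the equations, can only leave the simplex where some $x_a$, $a\in\Lambda\cup\{e\}$, vanishes. It must therefore first reach a point at which one of the inequalities is an equality. Hence $R$ is the cone with vertex $v$ over the set of such points.
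\end{proof}

\begin{pro}\label{pro_cone}
The set $\ov Q$ is homeomorphic to the cone over $\ov Q\setminus Q$, by a map which is the identity on the base and such that every ray, with the vertex removed, lies in a single stratum.
\end{pro}

\begin{proof}
The manifold $F$ is transverse to the strata, and hence inherits a Whitney stratification. The closed submanifold $V=F\cap X_k$ is the union of its strata of lowest dimension. Take a tubular neighborhood $O$ of $V$ in $F$, with retraction $\pi$ and squared normal distance $r$. By condition $(b)$, we may assume that $(\pi,r)$ is a submersion on every stratum of $O\setminus V$ \cite{ma}.

Let $\psi$ be a gauge on $O$, and let $\phi$ be the restriction of $\psi/2$ to $V$. The core of $V$ is homeomorphic to the manifold with corners $\ov F\cap X_k$, so it is a PL manifold by (B). The trace of $\tau$ on it is a cone by Lemma \ref{lem_center}, and is thus collapsible. By Lemma \ref{lem_unique} and (D), for $\eta$ small and then $\ep$ small,
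$$B=\{x\in V:\ \phi(x)\geq\eta,\ \rho_\alpha(x)\leq\ep\}$$
is a closed ball, whose interior $B^\circ$ is given by the strict inequalities.

Let us compute $N_\tau F$ in $O$, with the gauge $\min(\psi,\phi\circ\pi)$ and the function $\max(\rho_\alpha\circ\pi,r)$. This gauge equals $\phi\circ\pi$ near $V$, so that
$$N_\tau F\simeq\pi^{-1}(B^\circ)\cap\{r<\ep\}.$$
By (C), the map $(\pi,r)$ is trivial over the product of $(0,\ep)$ with a small cube around any point of $B$. Near $B$, the map $\pi$ therefore makes $\{r<\ep\}$ into a locally trivial bundle of stratified sets, whose fiber is an open cone. Over the ball $B$ this bundle is trivial, by the usual subdivision of $B$ into small cubes.

Thus $Q$ is homeomorphic, compatibly with the strata, to the product of a Euclidean space and an open cone. This product is again an open cone, whose core is a closed cone together with its base. We conclude by Lemma \ref{lem_corners} (1).
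\end{proof}

\subsection{End of the proof of Theorem \ref{thm_tiles}.}
After stage $d$ the set $P$ is empty, so the pieces partition $X$. By Lemma \ref{lem_corners} (1), the closure of $Q_{\Sigma,\alpha}$ is the union of the pieces $Q_{\Sigma',\alpha'}$ such that
$$\Sigma\cup\{\alpha\}\subset\Sigma'\cup\{\alpha'\}.$$
Apart from $Q_{\Sigma,\alpha}$ itself, these have smaller dimension. We triangulate the closed pieces by induction on their dimension, coning the triangulation of $\ov Q\setminus Q$ by means of Proposition \ref{pro_cone}. We obtain a triangulation of $X$ by the order complex of the pieces, in which every open simplex lies in a stratum. A piece lies in the closure of at most $2^{d+1}$ pieces, so the number of simplices is at most $C$ times the number of pieces.

It remains to count the pieces. Let $Q_{\Sigma,\alpha}$ be one of them, and put $\Theta=(\Sigma\cup\{\alpha\})^*$. By Lemmas \ref{lem_models} and \ref{lem_incidence}, there are marks $\sigma_\beta\subset\tau_\beta$, $\beta\in\Theta$, with $\sigma_\beta\subset\ov\sigma_\gamma$ whenever $\beta<\gamma$. For each stage occurring in $\Theta$, take the last handle $\gamma\in\Theta$ of this stage and a tile containing $\tau_\gamma$. These tiles form a flag, which we assign to the piece.

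The tile chosen at stage $k$ is closed in $X_k\setminus X_{k-1}$. It therefore contains $\sigma_\beta$ for all the handles $\beta\in\Theta$ of that stage. Now, for $\gamma\in\Theta$, every tile of $I_\gamma$ contains some $\tau_\beta$ with $\beta\in\Theta$. Hence $I_\gamma\subset\mathcal I$, where $\mathcal I$ is the set of the tiles which meet a tile of the flag.

The set $\mathcal I$ has bounded cardinality. A handle $\gamma$ is determined by $(\Sigma_\gamma,I_\gamma,\tau_\gamma)$, and the elements $\beta$ of $\Sigma_\gamma$ belong to earlier stages and satisfy $I_\beta\subset I_\gamma$. By induction on the stage, only a bounded number of handles satisfy $I_\gamma\subset\mathcal I$. Each flag is thus assigned to a bounded number of pieces. This proves Theorem \ref{thm_tiles}, and with it Theorem \ref{thm_main}. \qed

\section{An example}\label{sect_example}

We now prove Theorem \ref{thm_lower}. The idea is that $c$ hypersurfaces through a subspace of codimension $c$ distinguish a hypersurface of that subspace, along which they fail to be transverse. This can be iterated.

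\subsection{The arrangement.}
Write $d+1=c_1+\dots+c_r$, with $c_i\geq2$ and $c_1\cdots c_r=\kappa(d+1)$. Given an integer $m\geq1$, put $m_1=m$ and $m_{i+1}=m_i^{c_i}$.

Split the coordinates of $\R^d$ into $r$ blocks. For $i<r$, the $i$-th block has $c_i$ coordinates, written $y_1,\dots,y_{c_i-1},z$ when $i$ is understood. The last block has coordinates $y_1,\dots,y_{c_r-1}$. Let $E_i\subset\R^d$ be the subspace on which the first $i-1$ blocks vanish.

A {\bf progression} of length $s$ is a family of polynomials $h+tg$, $t=0,\dots,s-1$, with $g\neq0$. We define by descending induction a set $\mathcal H_i$ of polynomials on $E_i$, which is the union of a bounded number of progressions of length $m_i$. Let
$$\mathcal H_r=\{y_l-t:\ 1\leq l<c_r,\ t=0,\dots,m_r-1\}.$$
Given $\mathcal H_{i+1}$, we attach to each of its progressions $h+tg$ the following $c_i$ progressions of length $m_i$:
$$h+tg,\qquad t\,m_i\,g,\qquad\dots,\qquad t\,m_i^{c_i-1}g .$$
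Let $\mathcal A_i$ be the union of all of them. Expanding $t$ in base $m_i$, we see that every element of $\mathcal H_{i+1}$ is a sum of $c_i$ elements of $\mathcal A_i$. We let $\mathcal H_i$ consist of the progression $z+tz$ and of the polynomials
$$y_l-za\quad(1\leq l<c_i),\qquad\quad y_1+\dots+y_{c_i-1}+za,\qquad\quad a\in\mathcal A_i .$$

Let $\Gamma\subset\RP^d$ be the union of the hyperplane at infinity $H_\infty$ and of the zero sets in $\R^d$ of the elements of $\mathcal H_1$. It is a union of at most $Cm$ hypersurfaces of degree at most $r\leq d$. Theorem \ref{thm_lower} thus follows from the next proposition, in which triangulations are not assumed to be semialgebraic.

\subsection{Its triangulations.}

\begin{pro}
Every triangulation of $\Gamma$ has at least $m^{\kappa(d+1)-1}/C$ simplices.
\end{pro}

\begin{proof}
Fix a triangulation, and call a set {\it saturated} if it is a union of open simplices. The saturated sets are stable under Boolean operations, closures, and passage to connected components.

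The set $\Gamma_0$ of the points near which $\Gamma$ is a topological $(d-1)$-manifold is saturated. Let $H$ be either $H_\infty$ or the zero set in $\R^d$ of an element of $\mathcal H_1$. It is a smooth $(d-1)$-manifold, so $H\cap\Gamma_0$ is open in $\Gamma_0$ by invariance of domain. Two distinct sets $H$ meet in dimension less than $d-1$, so the sets $H\cap\Gamma_0$ are disjoint. They are thus unions of components of $\Gamma_0$, and $H\cap\Gamma_0$ is dense in $H$. Taking closures, and removing $H_\infty$ when $H$ is affine, we see that every $H$ is saturated.

We claim that the zero set in $E_i$ of every element of $\mathcal H_i$ is saturated. Assume this for $i$, and let $f=a_1+\dots+a_{c_i}\in\mathcal H_{i+1}$, with $a_l\in\mathcal A_i$. The subset of $E_i$ defined by
$$z\neq0,\qquad y_l=za_l\ \ (l<c_i),\qquad y_1+\dots+y_{c_i-1}+za_{c_i}=0$$
is saturated. Given the other conditions, the last equation amounts to $f=0$. The closure of this set therefore meets $E_i\cap\{z=0\}$ exactly in $E_{i+1}\cap\{f=0\}$. This proves the claim.

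For each $i<r$, choose $a_1,\dots,a_{c_i-1}\in\mathcal A_i$, and let $Z_i\subset E_i$ be defined by $y_l=za_l$, $l<c_i$. Let $Z_r$ be a point of $E_r$ with coordinates in $\{0,\dots,m_r-1\}$. These are saturated manifolds, of strictly decreasing dimensions, and $Z_{i+1}\subset E_{i+1}\subset Z_i$.

Every simplex of $Z_i$ is a face of a simplex of $Z_i$ of dimension $\dim Z_i$. We can therefore find open simplices $\sigma_i\subset Z_i$, with $\dim\sigma_i=\dim Z_i$, such that $\sigma_{i+1}$ is a face of $\sigma_i$. Two different choices of $Z_i$ meet in smaller dimension, so $\sigma_i$ determines $Z_i$. The number of distinct sequences $(\sigma_1,\dots,\sigma_r)$ is thus at least
$$\prod_{i=1}^r m_i^{c_i-1}=m^{c_1\cdots c_r-1}=m^{\kappa(d+1)-1}.$$
As a given simplex $\sigma_1$ starts only a bounded number of such sequences, the proposition follows.
\end{proof}

\begin{rem}
The exponent first exceeds the dimension for $d=4$. Taking $(c_1,c_2)=(2,3)$, we get about $m$ hypersurfaces of degree at most two in $\R^4$, all containing the plane $E_2$. They distinguish in this plane a grid with $m^4$ vertices. Each vertex is adjacent to each hypersurface, which forces a number of simplices of order $m^5$.
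\end{rem}

\end{document}
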